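\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bU}{\mathbf{U}}
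\newcommand{\vol}{\sqrt{|g|}\,dx}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On Onsager's conjecture for conformal relativistic fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the relativistic Euler equations with the conformal equation of
state $p=\rho/3$ on an arbitrary smooth spacetime with three-dimensional
periodic slices. For every $\beta<1/3$ we construct $\beta$-H\"older
continuous weak solutions whose total entropy is any prescribed smooth
positive function of time, and uncountably many of them share their initial
data. Entropy is conserved when $\beta>1/3$, so the exponent is sharp. We
also show that every smooth, conserved, trace-free and positive definite
tensor is a weak limit of stress-energy tensors of $\beta$-H\"older
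continuous solutions.
\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a smooth Lorentzian metric of signature $(-,+,+,+)$ on
$\R\times\T^3$, $\T^3=(\R/2\pi\Z)^3$, for which the slices $\{t\}\times\T^3$
are spacelike. A conformal perfect fluid on $[0,1]\times\T^3$ is governed by
\begin{equation}\label{eqn.E0}
\div\big((\rho+p)\,u\otimes u+p\,g^{-1}\big)=0,\qquad \rho=3p .
\end{equation}
Here $\div$ is the covariant divergence, $\rho>0$ is the energy density, $p$
is the pressure, and the four-velocity $u$ is a future-directed unit timelike
vector field. The relation $\rho=3p$ says that the stress-energy tensor is
trace-free. It is the equation of state of radiation, of ultra-relativistic
gases and of conformal field theories \cite{BRSSS}. Turbulence in conformal
fluids has been observed numerically, together with its counterpart in the
dual black hole spacetimes \cite{CLMRS,ACL}.

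The system is quadratic in the vector field $U=2\sqrt p\,u$. Write
$S^\circ=S-\frac14(\tr_gS)g^{-1}$ for the trace-free part of a symmetric
contravariant tensor, and $|U|_g=\sqrt{-g(U,U)}$. Then \eqref{eqn.E0} reads
\begin{equation}\label{eqn.E}
\div\cT(U)=0,\qquad \cT(U):=(U\otimes U)^\circ .
\end{equation}
By a \emph{weak solution} we mean a continuous future-directed timelike field
$U$ which solves \eqref{eqn.E} in the sense of distributions. In particular it
has neither vacuum nor shocks. Up to a constant factor, the entropy current
and the total entropy are
\[
\cJ(U):=|U|_g^{1/2}U=(4p)^{3/4}u,\qquad
\cS[U](t):=\int_{\T^3}\cJ^0(U)\vol .
\]
Every smooth timelike field satisfies
\begin{equation}\label{eqn.entropy}
\div\cJ(U)=-|U|_g^{-3/2}\,g\big(U,\div\cT(U)\big),
\end{equation}
so smooth solutions conserve entropy. Since the conservation of energy is one
of the equations \eqref{eqn.E}, it is the entropy that plays here the role of
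the kinetic energy in Onsager's theory of turbulence \cite{On49}.

For the incompressible Euler equations, Onsager conjectured that $1/3$ is the
H\"older threshold for the conservation of energy. Conservation above $1/3$
was proved in \cite{CET}, after \cite{Ey94}. The construction of
non-conservative continuous solutions began with De Lellis and
Sz\'ekelyhidi \cite{DS13}. After \cite{BDIS,DaSz} and other works, the range
below $1/3$ was covered by Isett \cite{Is18}; see \cite{BDSV} for prescribed
energy and \cite{GR} for two dimensions. For the non-relativistic isentropic
equations, Giri and Kwon \cite{GK} constructed entropy solutions of class
$C^{1/7-}$. Recently Mao and Qu \cite{MQ} reached $C^{1/3-}$ without the
entropy inequality, and Giardi and Sz\'ekelyhidi \cite{GS} reached the same
exponent for ideal magnetohydrodynamics.

Eyink and Drivas \cite{ED} extended Onsager's theory to relativistic fluids,
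conformal ones included. They proposed that relativistic turbulence is
described by weak solutions with anomalous entropy production, and showed that
this is impossible above the exponent $1/3$; see \cite{GMS} for general
conservation laws. To our knowledge it has remained open whether the threshold
is sharp for \eqref{eqn.E0}. Our first result shows that it is.

\begin{thm}\label{thm.onsager}
Let $0<\beta<1/3$ and let $e\in C^\infty([0,1])$ be positive. There are
uncountably many weak solutions $U\in C^\beta([0,1]\times\T^3)$ of
\eqref{eqn.E}, all with the same initial data, such that
\[
\cS[U](t)=e(t)\qquad\text{for all }t\in[0,1].
\]
\end{thm}

\begin{rem}
If $\beta>1/3$, every weak solution in $C^\beta$ satisfies $\div\cJ(U)=0$; a
proof for general $g$ is included in Lemma \ref{lem.rigid}. Taking $e$
strictly increasing in Theorem \ref{thm.onsager} gives flows without shocks
whose total entropy grows. We control only the total entropy and do not claim
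the local inequality $\div\cJ(U)\ge0$. The metric is a fixed background
throughout.
\end{rem}

The tensor $\cT(U)$ is positive definite as a quadratic form on covectors.
Hence weak limits of stress-energy tensors of solutions are conserved,
trace-free and positive semidefinite. Our second result is an $h$-principle
which gives the converse in the smooth, positive definite case.

\begin{thm}\label{thm.h}
Let $\overline T$ be a smooth, symmetric, trace-free and positive definite
tensor on a neighborhood of $[0,1]\times\T^3$ with $\div\overline T=0$. There
is $e_0>0$ with the following property. For every $0<\beta<1/3$ and every
smooth $e$ with $0<e<e_0$, there are weak solutions
$U^{(n)}\in C^\beta([0,1]\times\T^3)$ such that $\cS[U^{(n)}]=e$ and
$\cT(U^{(n)})\overset{*}{\rightharpoonup}\overline T$ in $L^\infty$.
\end{thm}

The proofs use convex integration with the Mikado flows of \cite{DaSz}. These
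flows are transported by the coarse velocity and must be restarted after each
turnover time. The obstacle to the exponent $1/3$ is that flows belonging to
consecutive time intervals intersect. In \cite{Is18,BDSV} this is avoided by
gluing exact solutions, and in \cite{GR,MQ} by a Newton iteration. Both devices
separate the error in time, which in a compressible fluid requires precise
estimates for an evolution with sound waves.

We separate the error in space instead. Where two time intervals overlap, we
move their stresses onto two disjoint systems of tubes at an intermediate
frequency. This leaves a smaller error, which we move onto finer tubes, and so
on a fixed number of times. At each level the partition of unity is adapted to
the tubes already in use, so that the two intervals never claim the same point.
The procedure is local. This makes it possible to keep the error trace-free,
which is essential because no oscillation of $U$ produces a trace in $\cT(U)$.
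The idea of cancelling a finite hierarchy of intermediate errors within one
stage, by further families of pipes, appears in a different form in
\cite{BMNV}.

\section{Outline of the proof}

Tensors are contravariant, two-tensors are symmetric, and all of them are
estimated through their components in the coordinates $(t,x)$. We write $\na$
for the spatial gradient, $\pa$ for the space-time gradient, and
$\norm{\cdot}_n$ for the space-time $C^n$ norm.

Given a future-directed timelike field $V$, set
\[
v^a=V^a/V^0,\qquad D_V=\pa_t+v\cdot\na,\qquad
\pi X=(X^a-v^aX^0)_{a=1,2,3}.
\]
Thus $\pi$ is the projection along $V$ onto the directions tangent to the
slices. Let $\ell:\R^3\to V^\perp$ be the inverse of $\pi|_{V^\perp}$. Both
maps act on two-tensors factor by factor. With
$\Pi=g^{-1}+|V|_g^{-2}V\otimes V$, the matrix $h:=\pi g^{-1}=\pi\Pi$ is
positive definite, and $\ell h=\Pi$. For $\mu\ge\nu\ge1$ we use the norms
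\[
[f]_{n;V,\mu,\nu}:=\max\big\{\norm{X_1\cdots X_kf}_0:\ 0\le k\le n,\
X_j\in\{\mu^{-1}\pa_1,\mu^{-1}\pa_2,\mu^{-1}\pa_3,\nu^{-1}D_V\}\big\}.
\]

\begin{defn}
A smooth tuple $(V,w,R)$ is a \emph{conformal Euler--Reynolds flow} if $V$ and
$U=V+w$ are future-directed timelike vector fields, $R$ is a trace-free
two-tensor, and
\begin{equation}\label{eqn.ER}
\div\big(\cT(U)+R\big)=0 .
\end{equation}
\end{defn}

The splitting $U=V+w$ separates a coarse field, of which we control many
derivatives, from the most recent oscillation.

\subsection{Induction scheme}

Given $\beta<1/3$, fix $\alpha\in(\beta,1/3)$, then $b\in(1,1+\alpha]$ with
$\alpha b<1/3$, and then an integer $K$ so large that
\begin{equation}\label{def.eps}
\varepsilon:=\frac2{3K}\quad\text{satisfies}\quad
8\varepsilon<\frac23-2\alpha b .
\end{equation}
For a large real number $\la_0$ and integers $q\ge0$ let
\[
\la_q=\la_0^{b^q},\quad N_q=\frac{\la_{q+1}}{\la_q},\quad
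\Ga_q=N_q^{\varepsilon},\quad a_q=\la_q^{-\alpha},\quad \nu_q=a_q\la_q,\quad
\de_q=a_{q+1}^2\Ga_q^{-2}.
\]
We also fix three integers independent of $q$ and $\la_0$. The first is
$L=3K$, so that $\Ga_q^L=N_q^2$. The second is any $n_0\geq L+3$ with
$\Ga_q^{n_0}\ge\la_{q+1}^{L+6}$. The third is $L'=(K+3)(n_0+L+5)$.

The $q$th tuple $(V_q,w_q,R_q)$, with $U_q=V_q+w_q$, is defined for times in
$\mathcal I_q=[-\nu_q^{-1},1+\nu_q^{-1}]$. Abbreviating
$[\cdot]_{n,q}=[\cdot]_{n;V_q,\la_q,\nu_q}$, the inductive estimates are
\begin{gather}
[\pa V_q]_{L',q}\le\nu_q,\qquad [w_q]_{L,q}\le a_q,\label{ind.U}\\
[R_q]_{L,q}\le\de_q\Ga_q^{-1},\label{ind.R}\\
\big[\cS[U_q]-e-\de_q\big]_{L,q}\le\de_q\Ga_q^{-1}.\label{ind.S}
\end{gather}
Here $e$ has been extended smoothly to a neighborhood of $[0,1]$.

\begin{prop}[Inductive proposition]\label{prop.ind}
Let $\cK$ be a compact set of future-directed timelike vectors based in
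$[-1,2]\times\T^3$. There are $M$ and $\Lambda_0$, depending only on
$g,\cK,\alpha,b,K,n_0$, such that the following holds for $\la_0\ge\Lambda_0$
and all $q$. Let $(V_q,w_q,R_q)$ be a conformal Euler--Reynolds flow on
$\mathcal I_q$ which satisfies \eqref{ind.U}--\eqref{ind.S}, with $V_q$ taking
values in $\cK$. Then there is a conformal Euler--Reynolds flow on
$\mathcal I_{q+1}$ which satisfies \eqref{ind.U}--\eqref{ind.S} for $q+1$, and
\begin{equation}\label{cauchy}
\norm{V_{q+1}-V_q}_0\le2a_q,\qquad
\norm{U_{q+1}-U_q}_0+\la_{q+1}^{-1}\norm{U_{q+1}-U_q}_1\le M\de_q^{1/2}.
\end{equation}
\end{prop}

Non-uniqueness is obtained by reversing the sign of the perturbation on one
time interval, as in \cite{DK,GK}.

\begin{prop}[Bifurcation]\label{prop.bif}
The new flow in Proposition \ref{prop.ind} can be constructed in two ways,
labelled by a sign, so that
\begin{equation}\label{eqn.distance}
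\norm{U^+_{q+1}-U^-_{q+1}}_{C^0([0,1]\times\T^3)}\ge M^{-1}\de_q^{1/2}.
\end{equation}
If two flows at step $q$ agree for $t\le t_*$, where $t_*\in[1/4,1/2]$, then
the flows constructed from them agree for $t\le t_*-\nu_q^{-1}$, whichever
signs are chosen.
\end{prop}

\subsection{Construction of a starting tuple}\label{sec.start}

A \emph{profile} is a smooth function $F(t,x,y)$ with $y\in\T^3$. Its average
in $y$ is denoted by $\av F$. Suppose that $\Phi(t,\cdot)$ are diffeomorphisms
of $\T^3$ with $D_V\Phi=0$, and that $\la$ is a positive integer. We write
$F^\la(t,x)=F(t,x,\la\Phi(t,x))$. For a two-tensor profile $S$,
\begin{equation}\label{eqn.twoscale}
\div(S^\la)=\la(\cA S)^\la+(\div S)^\la,\qquad
(\cA S)^\kappa:=\pa_\iota\Phi^m\,\pa_{y_m}S^{\iota\kappa},
\end{equation}
where $\div S$ is taken at fixed $y$.

\begin{lem}[Mikado flows]\label{lem.mikado}
Let $\mathcal N$ be a compact set of positive definite $3\times3$ matrices.
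There is a smooth field $W(A,y)$, defined for $A$ near $\mathcal N$ and
$y\in\T^3$, such that
\[
\na_y\cdot W=0,\qquad W\cdot\na_yW=0,\qquad \av{W\otimes W}=A,
\]
and $\av{G(W)}=0$ for every continuous odd function $G$. Any finite number of
such fields can be chosen with supports in disjoint subsets of $\T^3$ which do
not depend on $A$.
\end{lem}

This is the construction of \cite{DaSz}. By Nash's lemma, quoted there, one has
$A=\sum_l\gamma_l(A)^2k_l\otimes k_l$ near $\mathcal N$, with finitely many
$k_l\in\Z^3$ and smooth $\gamma_l$. One sets
$W=\sum_l\gamma_l(A)\psi_l(y)k_l$, where $k_l\cdot\na\psi_l=0$,
$\av{\psi_l^2}=1$, and the $\psi_l$ are supported in disjoint thin periodic
tubes. We take each $\psi_l$ odd with respect to the axis of its tube. Finitely
many rational lines in $\T^3$ can be translated so as to be disjoint, which
gives the last assertion.

Let $\overline T$ be as in Theorem \ref{thm.h}. We work on a compact time
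interval containing $[0,1]$ in its interior. Diagonalizing $g^{-1}$ with
respect to the positive definite form $\overline T$ gives
\[
\overline T=\bar\rho\,\bar u\otimes\bar u+\Sigma,\qquad \bar\rho=\tr_g\Sigma,
\]
where $\bar u$ is a future-directed unit timelike field and $\Sigma$ is a
positive definite tensor on $\bar u^\perp$. The negative eigenvalue is simple,
so these fields are smooth. In this subsection $\pi,\ell,\Pi$ refer to
$V=\bar u$, and $\Phi$ solves $D_{\bar u}\Phi=0$ with $\Phi(0,x)=x$.

As in \cite[Section 2.2]{GK}, we let the pressure be free of oscillations and
supply the missing stress by Mikado flows. Fix $P_1>0$ with $\Sigma-P_1\Pi$
positive definite on $\bar u^\perp$. For $0\le P\le P_1$ define the profiles
\[
\mathbf w=\ell\,\na\Phi^{-1}
W\big(\na\Phi\,\pi(\Sigma-P\Pi)\,\na\Phi^\top,y\big),\qquad
\bU=\big(4P+g(\mathbf w,\mathbf w)\big)^{1/2}\bar u+\mathbf w .
\]
Then $g(\bU,\bU)=-4P$ and $\av{\mathbf w\otimes\mathbf w}=\Sigma-P\Pi$. Odd
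functions of $\mathbf w$ have zero average, so
\begin{equation}\label{eqn.mean0}
\av{\cT(\bU)}=(P+\bar\rho)\,\bar u\otimes\bar u+\Sigma-P\Pi+Pg^{-1}
=\overline T .
\end{equation}
For $P>0$ we have $d\Phi^m(\bU)=W^m$ and $W\cdot\na_y\bU=0$, and therefore
$\cA\cT(\bU)=0$.

The averaged total entropy is
\[
\overline\cS(t,P)=(4P)^{1/4}m(t,P),\qquad
m=\int_{\T^3}\big\langle(4P+g(\mathbf w,\mathbf w))^{1/2}\big\rangle
\,\bar u^0\vol .
\]
The profile $\mathbf w$ is smooth in $P\in[0,P_1]$ and does not vanish
identically in $y$. Hence $c\le m\le C$ and $\pa_Pm\ge-C$ for some $c,C>0$. It
follows that $\pa_P\overline\cS>0$ on some interval $(0,P_0]$, while
$\overline\cS\to0$ as $P\to0$. Set $e_0=\min_t\overline\cS(t,P_0)$. If
$0<e<e_0$ and $\la_0$ is large, the equation
\[
\overline\cS(t,P(t))=e(t)+\de_0
\]
defines a smooth function $P(t)$ near $[0,1]$. It is bounded away from zero and
has bounded derivatives, uniformly in $\la_0$. We insert it into $\bU$ and put
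\[
\Lambda=\lceil\nu_0/\Ga_0\rceil,\qquad V_0=U_0=\bU^\Lambda,\qquad w_0=0 .
\]
By \eqref{eqn.twoscale} and \eqref{eqn.mean0}, $\div\cT(U_0)=F^\Lambda$ for a
profile $F$ of zero average with uniformly bounded derivatives. Apply Lemma
\ref{lem.param} to $-F$ with $\mu=\nu=1$, and remove the remainder by Lemma
\ref{lem.crude}. This gives a trace-free $R_0$ which solves \eqref{eqn.ER}.
With constants independent of $\la_0$,
\[
\norm{U_0}_n\lec_n\Lambda^n,\qquad
\norm{R_0}_n\lec\Lambda^{n-1}\quad(n\le L),\qquad
\norm{\cS[U_0]-e-\de_0}_L\lec\Lambda^{-1},
\]
where the last bound is Lemma \ref{lem.param}(ii). By \eqref{def.eps} we have
$\la_0^{1-\alpha-2\alpha b}\ge\Ga_0^5$, and so
$\Lambda^{-1}\le\de_0\Ga_0^{-2}$. Since also $\Lambda\le2\nu_0/\Ga_0$, the
estimates \eqref{ind.U}--\eqref{ind.S} hold for $q=0$ once $\la_0$ is large.

\subsection{Proof of Theorem \ref{thm.h}}

The values of $V_0$ lie in a compact set of timelike vectors which does not
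depend on $\la_0$. Let $\cK$ be a compact neighborhood of this set, still
consisting of future-directed timelike vectors. For large $\la_0$ the sum
$\sum_qa_q$ is small. By \eqref{cauchy} all the $V_q$ then take values in
$\cK$, and Proposition \ref{prop.ind} can be applied indefinitely.
Interpolation gives
\[
\norm{U_{q+1}-U_q}_{C^\beta([0,1]\times\T^3)}\lec\la_{q+1}^{\beta-\alpha}.
\]
Hence $U_q$ converges in $C^\beta$ to a field $U$ with values in $\cK$. By
\eqref{ind.R} and \eqref{ind.S}, $U$ is a weak solution with $\cS[U]=e$. As
$\la_0\to\infty$ we have $\norm{U-U_0}_0\to0$, and
$\cT(U_0)=\cT(\bU)^\Lambda\overset{*}{\rightharpoonup}\overline T$ by
\eqref{eqn.mean0}. \qed

\subsection{Proof of Theorem \ref{thm.onsager}}

We first note that a tensor $\overline T$ as in Theorem \ref{thm.h} exists for
every $g$. Let $f\ge0$ be a smooth function on the bundle of future-directed
null vectors which is invariant under the geodesic flow. We take its
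restriction to $t=0$ to be compactly supported and positive on all vectors of
Euclidean length one. Every null geodesic crosses $t=0$, because the slices are
compact and spacelike. Thus $f$ is positive on an open subset of every null
cone. The stress-energy tensor of this massless Vlasov field is then smooth,
conserved, trace-free and positive definite; see \cite{An}.

The equation is invariant under $U\mapsto cU$ for constants $c>0$, and
$\cS[cU]=c^{3/2}\cS[U]$. So we may assume $e<e_0$. Run the iteration above with
an arbitrary sequence of signs in Proposition \ref{prop.bif}. For large
$\la_0$ we have $\sum_q\nu_q^{-1}<1/4$, and all the resulting solutions agree
on $[0,1/4]$. If two sequences first differ at step $q$, then by \eqref{cauchy}
and \eqref{eqn.distance} the distance between their limits is at least
\[
M^{-1}\de_q^{1/2}-2M\sum_{q'>q}\de_{q'}^{1/2}.
\]
This is positive for every $q$ when $\la_0$ is large. \qed

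\section{Construction of the correction}\label{sec.correction}

From now on $q$ is fixed, and we write $N,\Ga,\de$ for $N_q,\Ga_q,\de_q$. Set
\begin{equation}\label{def.par}
\nu=\Ga\nu_q,\qquad \mu_k=\lceil\Ga^{k+1}\la_q\rceil\quad(0\le k\le K),\qquad
\la=\lceil\la_{q+1}/\Ga\rceil .
\end{equation}
Implicit constants depend only on the data listed in Proposition
\ref{prop.ind}, and $\la_0$ is large with respect to all of them.

\subsection{Regularization and flow maps}

Let $f\mapsto\tilde f$ be the smoothing operator of Lemma \ref{lem.reg}, and
define
\[
V=V_{q+1}=V_q+\tilde w_q,\qquad Q_0=(\tilde R_q)^\circ,\qquad
\gamma=\cS[U_q]-e-\de .
\]
In what follows $D=D_V$, and $\pi,\ell,h,\Pi$ refer to this field $V$. Put
$s=\nu t$. For $j\in\Z$ let $\Phi_j$ solve $D\Phi_j=0$ on $|s-j|\le2$, with
$\Phi_j=x$ at $s=j$. We use only those $j$ for which this interval meets
$\mathcal I_{q+1}$.

\subsection{Trace-free tensors}

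We regard a symmetric $3\times3$ matrix $B$ as a tensor tangent to the slices,
and set
\[
B^\flat=B+|V|_g^{-2}(\tr_gB)\,V\otimes V .
\]
Then $B^\flat$ is trace-free and $\pi B^\flat=B$. Since $d\Phi_j(V)=0$, a
matrix profile $B$ satisfies $\cA B^\flat=0$ whenever
$\na\Phi_j\,B\,\na\Phi_j^\top$ is divergence-free in $y$.

The next lemma identifies the errors which can be absorbed by a linear change
of the fluid variables. It replaces the usual absorption of multiples of the
identity into the pressure.

\begin{lem}\label{lem.alg}
The linear map $\cT'(V)z=(V\otimes z+z\otimes V)^\circ$ has a left inverse
$\cZ$ which depends smoothly on $(t,x,V)$. If $S$ is trace-free and $\pi S$ is
a multiple of $h$, then $\cT'(V)\cZ S=S$. Moreover
$\cZ\Pi^\circ=V/(2|V|_g^2)$.
\end{lem}

\begin{proof}
The tensor $V\otimes z+z\otimes V$ has rank at most two, so it is a multiple of
$g^{-1}$ only if $z=0$. Thus $\cT'(V)$ is injective, and we let $\cZ$ be its
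Euclidean pseudo-inverse. If $\pi S=ch$, then $\pi(S-cg^{-1})=0$. This means
that $S-cg^{-1}=V\otimes z+z\otimes V$ for some $z$, and taking trace-free
parts gives $S=\cT'(V)z$. Finally,
$\Pi^\circ=|V|_g^{-2}(V\otimes V)^\circ$.
\end{proof}

\subsection{Partitions of unity}\label{sec.partition}

Choose $f_1,\dots,f_6\in\Z^3$ such that the $f_l\otimes f_l$ form a basis of
the symmetric matrices, and write $A=\sum_lc_l(A)f_l\otimes f_l$. For
$c\in\{0,1\}$ choose smooth functions $\varphi_{c,l}$ on $\T^3$ with
$f_l\cdot\na\varphi_{c,l}=0$ and $\av{\varphi_{c,l}}=1$, supported in twelve
disjoint tubes. The matrix field
\[
\Xi_c(A,y)=\sum_{l=1}^6c_l(A)\,\varphi_{c,l}(y)\,f_l\otimes f_l
\]
is linear in $A$, divergence-free in $y$, and has average $A$. We also fix the
following smooth functions:
\begin{itemize}
\item $\varrho_0,\varrho_1:\T^3\to[0,1]$ with disjoint supports and
$\varrho_c=1$ on $\bigcup_l\supp\varphi_{c,l}$;
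\item $\eta:\T^3\to[-\frac14,\frac14]$ with $\eta=-\frac14$ on
$\supp\varrho_0$ and $\eta=\frac14$ on $\supp\varrho_1$;
\item $H:\R\to[0,1]$ with $H=0$ on $(-\infty,\frac7{16}]$ and $H=1$ on
$[\frac9{16},\infty)$;
\item $\theta\in C_c^\infty(-\frac58,\frac58)$ and
$\zeta\in C_c^\infty(-\frac18,\frac98)$ with
$\sum_{i\in\Z}\theta^2(\cdot-i)=\sum_{j\in\Z}\zeta^2(\cdot-j)=1$.
\end{itemize}
We now deform the time variable. Let $\sigma_0=s$ and define recursively
\begin{equation}\label{def.sigma}
\sigma_{k+1}=j+H\big(\sigma_k-j+\eta(\mu_{k+1}\Phi_j)\big)
\qquad\text{for }j\le s\le j+1 .
\end{equation}
An \emph{index} is a triple $I=(k,j,c)$ with $0\le k<K$, $j\in\Z$ and
$c\in\{0,1\}$. Its \emph{level} is $k$ and its \emph{color} is $i(I)=j+c$. Set
\[
\chi_I=\zeta(s-j)\,\theta(\sigma_k-j-c),\qquad
\kappa_I=\chi_I\,\varrho_c(\mu_{k+1}\Phi_j).
\]
At any given time at most $4K$ of the $\chi_I$ are nonzero. The following
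separation property is the main point of the construction.

\begin{prop}\label{prop.supports}
The functions $\sigma_k$ are smooth, and $\sum_{j,c}\chi_{(k,j,c)}^2=1$ for
each $k$. If $I$ and $I'$ have different colors, then $\kappa_I\kappa_{I'}=0$,
whatever their levels.
\end{prop}

\begin{proof}
For $j\le s\le j+1$ we have $j\le\sigma_k\le j+1$. If $\sigma_k-j\le3/16$, then
$\sigma_{k+1}=j$, and if $\sigma_k-j\ge13/16$, then $\sigma_{k+1}=j+1$. This
has two consequences. First, $\sigma_k=j$ for $|s-j|\le3/16$ and $k\ge1$, so
\eqref{def.sigma} defines smooth functions. Second, once $\sigma_k(t,x)$ is an
integer, it keeps that value at all later levels.

On the support of $\zeta(s-j)$ we have $j-\frac18<\sigma_k<j+\frac98$. Hence
only $i=j$ and $i=j+1$ contribute there to $\sum_i\theta^2(\sigma_k-i)=1$. This
gives the partition of unity.

Suppose that $\kappa_I(t,x)\ne0$ with $I=(k,j,c)$. We claim that
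$\sigma_{k+1}(t,x)=j+c$. If $j\le s\le j+1$, the argument of $H$ in
\eqref{def.sigma} is smaller than $\frac58-\frac14$ when $c=0$, and larger than
$\frac38+\frac14$ when $c=1$. The claim follows in this case. If
$j-\frac18<s<j$, then $c=0$ and $\sigma_{k+1}=j$. If $j+1<s<j+\frac98$, then
$c=1$ and $\sigma_{k+1}=j+1$. Since integer values persist, we conclude that
$\sigma_K=i(I)$ wherever $\kappa_I\ne0$.
\end{proof}

\subsection{Moving the stress onto the tubes}\label{sec.move}

Suppose that the trace-free tensor $Q_k$ has been defined for some $k<K$. For
$I=(k,j,c)$ consider the profiles
\[
A_I=\na\Phi_j^{-1}\,\Xi_c\big(\na\Phi_j(\pi Q_k)\na\Phi_j^\top,y\big)\,
\na\Phi_j^{-\top},\qquad S_I=\chi_I^2\,(A_I-\pi Q_k)^\flat ,
\]
with phase $\Phi_j$. They satisfy $\av{S_I}=0$ and $\cA S_I=0$. Let $\cB_\mu$
be the approximate inverse of the divergence from Lemma \ref{lem.param}, and
set
\begin{equation}\label{def.Q}
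\hat A_I=A_I^{\mu_{k+1}},\qquad S_k=\sum_{j,c}S_I^{\mu_{k+1}},\qquad
Q_{k+1}=-\sum_{j,c}\big(\cB_{\mu_{k+1}}\div S_I\big)^{\mu_{k+1}} .
\end{equation}
The tensor $S_k+Q_{k+1}$ is trace-free, and it is divergence-free up to the
remainder in that lemma. Since $\varrho_c=1$ on the support of $\Xi_c$,
Proposition \ref{prop.supports} gives
\begin{equation}\label{eqn.moved}
\pi\mathsf Q=\sum_I\kappa_I^2\hat A_I,\qquad\text{where}\quad
\mathsf Q:=\sum_{k<K}(Q_k+S_k).
\end{equation}

\subsection{The oscillation and its correctors}

Let $d_k=\de\Ga^{-k}$ for $1\le k<K$. A positive function $d_0(t)$, comparable
to $\de$, will be chosen in Section \ref{sec.d0}. For $I=(k,j,c)$ of color $i$
put
\[
M_I=\na\Phi_i\big(h+d_k^{-1}\hat A_I\big)\na\Phi_i^\top .
\]
Proposition \ref{prop.est} shows that these matrices lie in a fixed compact set
$\mathcal N$ of positive definite matrices. Let $W_{k,c}$ be $2K$ Mikado flows
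for $\mathcal N$ with disjoint supports, and write
$W_{k,c}=\curl_y\Omega_{k,c}$ with $\av{\Omega_{k,c}}=0$. Define the profiles
\[
X_I=d_k^{1/2}\kappa_I\,\na\Phi_i^{-1}W_{k,c}(M_I,y),\qquad
Z_I=\frac{d_k^{1/2}\kappa_I}{\det\na\Phi_i}\,
\na\Phi_i^\top\Omega_{k,c}(M_I,y).
\]
Their phase is $\Phi_i$, which depends only on the color.

Two distinct indices of the same color have the same phase and different pairs
$(k,c)$. Indices of different colors are separated by Proposition
\ref{prop.supports}. Together with \eqref{eqn.moved}, this yields
\begin{equation}\label{eqn.cancel}
X_I^\la\otimes X_{I'}^\la=0\quad(I\ne I'),\qquad
\sum_I\av{X_I\otimes X_I}=\mathsf m\,h+\pi\mathsf Q,\qquad
\mathsf m:=\sum_Id_k\kappa_I^2 .
\end{equation}
The Euclidean curl satisfies
$\la^{-1}\curl(Z_I^\la)=X_I^\la+\la^{-1}(\curl_xZ_I)^\la$. Accordingly we set
\[
Y_o=\ell\sum_IX_I^\la,\qquad Y_c=\la^{-1}\ell\sum_I(\curl_xZ_I)^\la,\qquad
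Y=Y_o+Y_c .
\]
Then $g(V,Y)=0$, and $\pi Y$ has zero Euclidean divergence. Introduce the
trace-free tensors
\[
S_T=V\otimes Y+Y\otimes V,\qquad
S_O=\sum_I\Big(\big(X_I\otimes X_I-\av{X_I\otimes X_I}\big)^\flat\Big)^\la .
\]
By \eqref{eqn.cancel}, the projection of
$\mathsf Q+S_O-(Y_o\otimes Y_o)^\circ$ is a multiple of $h$. Let $z$ be the
image of this tensor under $\cZ$. Lemma \ref{lem.alg} gives
\begin{equation}\label{def.z}
\cT'(V)z+(Y_o\otimes Y_o)^\circ=\mathsf Q+S_O .
\end{equation}
The new fields are
\[
U_{q+1}=U_q+Y+z,\qquad w_{q+1}=U_{q+1}-V=(w_q-\tilde w_q)+Y+z .
\]

\subsection{Choice of the weight $d_0$}\label{sec.d0}

For a vector $Y$ orthogonal to $V$ we have
\begin{equation}\label{eqn.taylor}
\cJ(V+Y)=\big(|V|_g^2-g(Y,Y)\big)^{1/4}(V+Y)
=\cJ(V)+|V|_g^{1/2}Y-\frac{g(Y,Y)}{4|V|_g^2}\cJ(V)+O(|Y|^3).
\end{equation}
Replace each profile of frequency $\la$ by its average. By
\eqref{eqn.cancel}, $Y$ becomes $0$, while $Y_o\otimes Y_o$ and $z$ become
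\[
\mathsf C=\mathsf m\,\Pi+\ell\pi\mathsf Q\qquad\text{and}\qquad
\bar z=\cZ(\mathsf Q-\mathsf C^\circ).
\]
The expected change of the total entropy is therefore
\[
\Delta(t)=\int_{\T^3}\Big(\cJ'(V)\bar z
-\frac{\tr_g\mathsf C}{4|V|_g^2}\cJ(V)\Big)^0\vol .
\]
We have $\cJ'(V)V=\frac32\cJ(V)$, $\tr_g\Pi=3$ and
$\cZ\Pi^\circ=V/(2|V|_g^2)$. So the terms containing $\mathsf m$ add up to
$-\frac32\mathsf m|V|_g^{-2}\cJ^0(V)$. Consequently
\[
\Delta=-d_0G+r,\qquad
G(t)=\frac32\int_{\T^3}\sum_{j,c}\kappa_{(0,j,c)}^2\,
\frac{\cJ^0(V)}{|V|_g^2}\vol ,
\]
where $r(t)$ is linear in $\mathsf Q,d_1,\dots,d_{K-1}$ and does not involve
$d_0$. We choose
\begin{equation}\label{def.d0}
d_0=G^{-1}\big(\de+\tilde\gamma+r-\de_{q+1}\big).
\end{equation}

\section{Definition of the new error}\label{sec.error}

We first compute the divergence of $S_T$. Write $Y=\sum_IY_I^\la$, where
\[
Y_I=\ell\hat Y_I=\hat Y_I+b_IV,\qquad \hat Y_I=X_I+\la^{-1}\curl_xZ_I,\qquad
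b_I=|V|_g^{-2}g(\hat Y_I,V).
\]
The field $\hat Y_I^\la$ has zero Euclidean divergence, and $D\Phi_i=0$. Hence,
with $\na^g$ the covariant derivative, $\div S_T=\sum_IF_I^\la$ for
\begin{equation}\label{def.FI}
F_I=\na^g_VY_I+\na^g_{Y_I}V+(\div V)Y_I
+\big(\hat Y_I\cdot\na\log\sqrt{|g|}+V^0Db_I+b_I\div V\big)V .
\end{equation}
These profiles have zero average, and the amplitudes in them are differentiated
only along $V$.

Next, the profiles $O_I=(X_I\otimes X_I-\av{X_I\otimes X_I})^\flat$ satisfy
$\cA O_I=0$ by Lemma \ref{lem.mikado}. Thus $\div S_O=\sum_I(\div O_I)^\la$.
The transport and oscillation errors are
\[
R_T=-\sum_I(\cB_\la F_I)^\la,\qquad R_O=-\sum_I(\cB_\la\div O_I)^\la .
\]
Let $R_E$ be the trace-free solution on $\mathcal I_{q+1}$, given by Lemma
\ref{lem.crude}, of
\begin{equation}\label{def.RE}
\div R_E=-\div\Big(\sum_{k<K}(S_k+Q_{k+1})+(S_T+R_T)+(S_O+R_O)\Big).
\end{equation}
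The mollification and corrector errors are
\begin{align*}
R_M&=(R_q-Q_0)-\big((w_q-\tilde w_q)\otimes(Y+z)
+(Y+z)\otimes(w_q-\tilde w_q)\big)^\circ,\\
R_C&=\big(Y_o\otimes Y_o-(Y+z)\otimes(Y+z)\big)^\circ .
\end{align*}
We define the trace-free tensor
\begin{equation}\label{def.R}
R_{q+1}=Q_K+R_T+R_O+R_E+R_M+R_C .
\end{equation}
Expanding the quadratic map $\cT$ and using \eqref{def.z}, we find
\[
\cT(U_{q+1})+R_{q+1}=\cT(U_q)+R_q+\sum_{k<K}(S_k+Q_{k+1})
+(S_T+R_T)+(S_O+R_O)+R_E .
\]
By \eqref{def.RE}, the new tuple solves \eqref{eqn.ER}.

\section{Preliminary estimates}

\subsection{Estimates on the flow maps}

\begin{lem}\label{lem.flow}
Let $V$ take values in a fixed compact set of future-directed timelike vectors,
and let $\mu\ge\nu\ge1$. Write $[\cdot]_m=[\cdot]_{m;V,\mu,\nu}$ and assume
$[\pa V]_n\lec\nu$. Then the following hold for $m\le n+1$.
\begin{enumerate}
\item[(i)] $[f_1f_2]_m\lec[f_1]_m[f_2]_m$, and $[\pa f]_{m-1}\lec\mu[f]_m$ if
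$m\ge1$. Every fixed smooth function $G$ satisfies $[G(t,x,V)]_m\lec1$.
\item[(ii)] If $D_V\Phi=0$ and $\Phi(t_0,x)=x$, then
$[\na\Phi]_n+[\na\Phi^{-1}]_n\lec1$ on $|t-t_0|\le2/\nu$.
\item[(iii)] On that interval, $[f]_m$ is comparable to the maximum of
$\mu^{-|\mathbf a|}\nu^{-l}\norm{\na^{\mathbf a}\pa_t^l(f\circ\Phi^{-1})}_0$
over $|\mathbf a|+l\le m$.
\item[(iv)] $\big[\int_{\T^3}f\,dx\big]_m\lec[f]_m$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows by induction on $m$ from the product and chain rules and from
$\pa_t=D_V-v\cdot\na$. In particular $[\na v]_n\lec\nu$.

For (ii), we have $D_V\na\Phi=-\na\Phi\,\na v$ and
$D_V\na\Phi^{-1}=\na v\,\na\Phi^{-1}$. Differentiating in $x$ and applying
Gr\"onwall's inequality along the flow gives
$|\na^l(\na\Phi^{\pm1})|\lec\mu^l$ for $l\le n$. In a general word we move each
$D_V$ to the right by means of
\[
[\nu^{-1}D_V,\mu^{-1}\pa_a]=-\nu^{-1}\pa_av\cdot\mu^{-1}\na ,
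\]
and then use the equation. This reduces the estimate to shorter words.

In the coordinates $(t,\Phi)$ the operator $D_V$ becomes $\pa_t$, and the two
spatial gradients differ by the factor $\na\Phi$. So (iii) follows from (ii).
Finally, (iv) follows from
$\frac d{dt}\int f\,dx=\int(D_Vf+f\,\na\cdot v)\,dx$.
\end{proof}

\subsection{Regularization}

\begin{lem}\label{lem.reg}
There is a linear operator $f\mapsto\tilde f$, from functions on
$\mathcal I_q\times\T^3$ to functions on
$[-\frac12\nu_q^{-1},1+\frac12\nu_q^{-1}]\times\T^3$, such that with
$V=V_q+\tilde w_q$,
\begin{gather*}
[\tilde f]_{L'+1;V,\mu_0,\nu}\lec\norm f_0,\qquad
[f-\tilde f]_{L;V,\mu_0,\nu}\lec N^{-2}[f]_{L,q},\\
[\pa V]_{L';V,\mu_0,\nu}\lec\nu,\qquad \norm{V-V_q}_0\le2a_q .
\end{gather*}
It maps functions of $t$ to functions of $t$. The value of $\tilde f$ at time
$t$ depends only on $f$ and $V_q$ up to time $t+\nu^{-1}$.
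\end{lem}

\begin{proof}
Take a partition of unity in time at the scale $\nu_q^{-1}$. We arrange that
the $\nu^{-1}$-neighborhood of the support of each element lies in a
subinterval of $\mathcal I_q$ of length at most $\nu_q^{-1}$. On each
subinterval pass to the Lagrangian coordinates of $V_q$ based at the left
endpoint. There convolve $f$, at the scales $\nu^{-1}$ in time and
$\mu_0^{-1}$ in space, with a fixed smooth kernel. The kernel is supported in
the unit ball and has integral one and vanishing moments of orders
$1,\dots,L$. Return to the original coordinates and sum against the partition
of unity.

Every derivative can be placed on the kernel. By Taylor's formula, a derivative
of order $l\le L$ of the convolution error, normalized at the scales
$(\la_q,\nu_q)$, is $O(\Ga^{l-L}[f]_{L,q})$. Normalizing at the scales
$(\mu_0,\nu)$ gains a further factor $\Ga^{-l}$. By Lemma
\ref{lem.flow}(iii) and $\Ga^L=N^2$, this proves the first two bounds with
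$V_q$ in place of $V$ in the norms. The bound on $\pa V$ in the same norm
follows, because $a_q\mu_0\lec\nu$. So does $\norm{\tilde w_q}_0\le2a_q$.

To pass from $V_q$ to $V$, note that
\[
\nu^{-1}D_V=\nu^{-1}D_{V_q}+\frac{\mu_0}{\nu}(v-v_q)\cdot\mu_0^{-1}\na,\qquad
\Big[\frac{\mu_0}\nu(v-v_q)\Big]_{L'+1;V_q,\mu_0,\nu}\lec1 .
\]
Hence $[\cdot]_{m;V,\mu_0,\nu}\lec[\cdot]_{m;V_q,\mu_0,\nu}$ for $m\le L'+1$.
\end{proof}

For large $\la_0$ the field $V$ takes values in a fixed compact timelike
neighborhood of $\cK$. Lemma \ref{lem.flow} therefore applies to it, with
$n=L'$ and any $\mu\ge\mu_0$.

We write $f\in\cO(a;\mu)$ if $[f]_{n;V,\mu,\nu}\lec a$ for every order $n$
still available. The construction starts with $L'$ derivatives. Each of the $K$
steps \eqref{def.Q} uses at most $n_0+2$ of them, and so does the final step of
frequency $\la$. By the choice of $L'$, at least $L+2$ derivatives remain at
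the end. For a profile, $F\in\cO(a;\mu)$ means that each $y$-derivative of $F$
satisfies this bound uniformly in $y$. Since $D\Phi_j=0$, Lemma
\ref{lem.flow}(ii) gives
\begin{equation}\label{eqn.eval}
F\in\cO(a;\mu),\quad\mu'\ge\mu\qquad\Longrightarrow\qquad
F^{\mu'}\in\cO(a;\mu').
\end{equation}
Thus raising the spatial frequency does not raise the cost $\nu$ of a material
derivative.

\section{Inverting the divergence}

The first lemma is a trace-free, space-time version of the parametrix for the
divergence equation in \cite{Is17}.

\begin{lem}\label{lem.param}
Let $V$ be as in Lemma \ref{lem.flow}, and let $D_V\Phi=0$ with
$\na\Phi^{\pm1}\in\cO(1;\mu)$. Let $F\in\cO(a;\mu)$ be a profile with
$\av F=0$, and let $\mu'\ge\mu$ be an integer.
\begin{enumerate}
\item[(i)] If $F$ is vector-valued, there are a trace-free profile
$\cB_{\mu'}F\in\cO(a/\mu';\mu)$ and a profile
$F_*\in\cO(a(\mu/\mu')^{n_0};\mu)$ such that
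\[
\div\big((\cB_{\mu'}F)^{\mu'}\big)=F^{\mu'}-F_*^{\mu'} .
\]
Both depend on $F$ linearly, and locally in $(t,x)$.
\item[(ii)] The function $\int_{\T^3}F^{\mu'}dx$ belongs to
$\cO(a(\mu/\mu')^{n_0};\mu')$.
\end{enumerate}
In each statement at most $n_0$ derivatives are lost.
\end{lem}

\begin{proof}
On the Fourier mode $e^{i\mathbf k\cdot y}$, $\mathbf k\ne0$, the operator
$\cA$ is contraction with $i\xi$, where $\xi=\mathbf k_m\,d\Phi^m$. Since
$\xi(V)=0$,
\[
|\xi|^2:=g^{-1}(\xi,\xi)=h(\na\Phi^\top\mathbf k,\na\Phi^\top\mathbf k)
\gtrsim|\mathbf k|^2 .
\]
For a vector $f$, and with $\xi^\sharp=g^{-1}\xi$, the tensor
\[
\frac{\xi^\sharp\otimes f+f\otimes\xi^\sharp}{|\xi|^2}
-\frac{\xi(f)}{3|\xi|^2}
\Big(\frac{2\,\xi^\sharp\otimes\xi^\sharp}{|\xi|^2}+g^{-1}\Big)
\]
is trace-free, and its contraction with $\xi$ is $f$. This defines a right
inverse $\cA^{-1}$ on profiles of zero average. It preserves $\cO(a;\mu)$,
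because the Fourier coefficients decay faster than any power of $|\mathbf k|$.

Set $F_0=F$, $B_n=(\mu')^{-1}\cA^{-1}F_n$ and $F_{n+1}=-\div B_n$. These
profiles have zero average, and $F_n\in\cO(a(\mu/\mu')^n;\mu)$. By
\eqref{eqn.twoscale}, $\div(B_n^{\mu'})=F_n^{\mu'}-F_{n+1}^{\mu'}$. So (i)
holds with $\cB_{\mu'}F=\sum_{n<n_0}B_n$ and $F_*=F_{n_0}$.

For (ii), expand $F$ in a Fourier series and integrate by parts $n_0$ times,
using
\[
e^{i\mu'\mathbf k\cdot\Phi}
=\frac{\na\Phi^\top\mathbf k}{i\mu'|\na\Phi^\top\mathbf k|^2}
\cdot\na e^{i\mu'\mathbf k\cdot\Phi}.
\]
The integral becomes $\int G^{\mu'}dx$ with $G\in\cO(a(\mu/\mu')^{n_0};\mu)$.
We conclude by \eqref{eqn.eval} and Lemma \ref{lem.flow}(iv).
\end{proof}

The remainders $F_*$ are so small that they can be removed by an inverse which
loses derivatives.

\begin{lem}\label{lem.crude}
Let $F$ be a smooth vector field on $\mathcal I\times\T^3$, where
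$\mathcal I\subset[-1,2]$ is a closed interval. There is a smooth trace-free
tensor $E$ with $\div E=F$ and $\norm E_L\lec\norm F_{L+2}$. Its value at time
$t$ depends only on $F$ up to time $t$.
\end{lem}

\begin{proof}
Let $\mathbf e_0,\dots,\mathbf e_3$ be an orthonormal frame with
$\mathbf e_1,\mathbf e_2,\mathbf e_3$ tangent to the slices. We look for
\[
E=P\Big(3\,\mathbf e_0\otimes\mathbf e_0+\sum_a\mathbf e_a\otimes\mathbf e_a\Big)
+\sum_am_a(\mathbf e_0\otimes\mathbf e_a+\mathbf e_a\otimes\mathbf e_0),
\]
which is trace-free. In frame components, and up to terms of order zero in
$(P,m)$, the equation reads
\[
3\,\mathbf e_0(P)+\sum_a\mathbf e_a(m_a)=F^0,\qquad
\mathbf e_0(m_a)+\mathbf e_a(P)=F^a .
\]
This is a linear symmetric hyperbolic system whose coefficients depend only on
$g$. Solve it with zero data at the left endpoint of $\mathcal I$. The energy
estimate in $H^{L+2}(\T^3)$, the equation itself for the time derivatives, and
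the embedding $H^2\subset C^0$ give the bound.
\end{proof}

\section{Estimates on the correction and on the new errors}

Put $\vartheta=\Ga^3N^{-2/3}\le1$. Recall that $\Ga^K=N^{2/3}$,
$\varepsilon<1/12$, $\alpha<1/3$, $b-1\le\alpha$ and
$a_q=\de^{1/2}\Ga N^\alpha$. These give, for $k<K$,
\begin{equation}\label{rel.par}
\frac{\mu_{k+1}}\la\lec\frac{\Ga^{k+3}}N\le\frac1\Ga,\qquad
\frac\nu\la\le\de^{1/2}\vartheta,\qquad
a_qN^{-2}\le\de^{1/2}\vartheta,\qquad \de^{1/2}\le N^{-1}\le\vartheta .
\end{equation}

\subsection{The correction}

\begin{prop}\label{prop.est}
We have $Q_k\in\cO(\de\Ga^{-k-1};\mu_k)$ for $0\le k\le K$. The function $d_0$
satisfies $d_0\gtrsim\de$ and $d_0\in\cO(\de;\mu_0)$. The matrices $M_I$ lie in
a compact set of positive definite matrices independent of $q$ and $\la_0$. For
$I$ of level $k$,
\begin{equation}\label{est.X}
X_I,\,Z_I\in\cO(\de^{1/2}\Ga^{-k/2};\mu_{k+1}).
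\end{equation}
Finally,
\begin{equation}\label{est.Y}
Y_o\in\cO(\de^{1/2};\la),\qquad Y_c\in\cO(\de^{1/2}\vartheta;\la),\qquad
z\in\cO(\de;\la).
\end{equation}
\end{prop}

\begin{proof}
By induction on $k$, \eqref{def.sigma} and \eqref{eqn.eval} show that
$\sigma_k-j\in\cO(1;\mu_k)$ on $|s-j|\le2$. Hence $\chi_I\in\cO(1;\mu_k)$ and
$\kappa_I\in\cO(1;\mu_{k+1})$.

The bound on $Q_0$ follows from \eqref{ind.R} and Lemma \ref{lem.reg}. If it
holds for $Q_k$, then $A_I,S_I\in\cO(\de\Ga^{-k-1};\mu_k)$ and
$\div S_I\in\cO(\de\Ga^{-k-1}\mu_k;\mu_k)$. Lemma \ref{lem.param} and
$\mu_k/\mu_{k+1}\lec\Ga^{-1}$ give the bound on $Q_{k+1}$. We also obtain
\[
\hat A_I\in\cO(\de\Ga^{-k-1};\mu_{k+1}),\qquad
\mathsf Q\in\cO(\de\Ga^{-1};\mu_K).
\]

For functions of time the spatial frequency is irrelevant. Lemma
\ref{lem.flow}(iv) thus gives $G\in\cO(1;\mu_0)$ and
$r\in\cO(\de\Ga^{-1};\mu_0)$. By \eqref{ind.S}, also
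$\tilde\gamma\in\cO(\de\Ga^{-1};\mu_0)$. The cutoffs $\chi_I$ of level zero
depend only on time and their squares sum to one. A change of variables gives
$\int\varrho_c^2(\mu_1\Phi_j)\,dx\gtrsim1$, and so $G\gtrsim1$. Since
$\de_{q+1}\le N^{-2\alpha b}\de$, the claims on $d_0$ follow from
\eqref{def.d0}.

Now $|d_k^{-1}\hat A_I|\lec\Ga^{-1}$, while $\na\Phi_i\,h\,\na\Phi_i^\top$ is
bounded and uniformly positive definite by Lemma \ref{lem.flow}(ii). This
proves the claim on $M_I$. None of the constants so far depends on the Mikado
flows $W_{k,c}$, which may now be fixed. The chain rule gives \eqref{est.X},
and \eqref{eqn.eval} gives the bounds on $Y_o$ and $z$. The contribution of
level $k$ to $Y_c$ has size
\[
\de^{1/2}\Ga^{-k/2}\,\frac{\mu_{k+1}}\la
\lec\de^{1/2}\,\frac{\Ga^{3+K/2}}N=\de^{1/2}\vartheta. \qedhere
\]
\end{proof}

\subsection{The Reynolds stress}

In the rest of the paper $[\cdot]$ stands for $[\cdot]_{L;V,\la,\nu}$.

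\begin{prop}\label{prop.R}
$[R_{q+1}]\lec\de\vartheta$.
\end{prop}

\begin{proof}
We treat the six terms of \eqref{def.R} in turn.

\emph{Residual stress.} Proposition \ref{prop.est} gives
$[Q_K]\lec\de\Ga^{-K}\le\de\vartheta$.

\emph{Transport error.} Each term of \eqref{def.FI} contains one material
derivative of an amplitude, one factor $\pa V$, or one factor $\pa g$. Hence
$F_I\in\cO(\de^{1/2}\nu;\mu_{k+1})$. By Lemma \ref{lem.param} and
\eqref{rel.par}, $[R_T]\lec\de^{1/2}\nu/\la\le\de\vartheta$.

\emph{Oscillation error.} By \eqref{est.X},
$\div O_I\in\cO(\de\Ga^{-k}\mu_{k+1};\mu_{k+1})$. The decay of the amplitude in
$k$ balances the growth of the frequency, and
\[
[R_O]\lec\max_{k<K}\frac{\de\Ga^{-k}\mu_{k+1}}\la\lec\frac{\de\Ga^3}N
\le\de\vartheta .
\]

\emph{Remainders.} The right-hand side of \eqref{def.RE} is a sum of remainders
from Lemma \ref{lem.param}. In each of them $a\lec\la_{q+1}$ and
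$\mu/\mu'\lec\Ga^{-1}$. Its $C^{L+2}$ norm is therefore
$O(\la_{q+1}^{L+3}\Ga^{-n_0})=O(\la_{q+1}^{-3})$. Lemma \ref{lem.crude} gives
$[R_E]\lec\norm{R_E}_L\lec\la_{q+1}^{-3}\le\de\vartheta$.

\emph{Mollification error.} We have $R_q-Q_0=(R_q-\tilde R_q)^\circ$. By Lemma
\ref{lem.reg}, \eqref{est.Y} and \eqref{rel.par},
$[R_M]\lec\de N^{-2}+a_qN^{-2}\de^{1/2}\lec\de\vartheta$.

\emph{Corrector error.} By \eqref{est.Y} and \eqref{rel.par},
$[R_C]\lec\de^{1/2}(\de^{1/2}\vartheta+\de)\lec\de\vartheta$.
\end{proof}

\subsection{The total entropy}

\begin{prop}\label{prop.S}
$\big[\cS[U_{q+1}]-e-\de_{q+1}\big]\lec\de\vartheta$.
\end{prop}

\begin{proof}
We have $U_q=V+(w_q-\tilde w_q)$ and $[w_q-\tilde w_q]\lec\de^{1/2}\vartheta$.
Taylor's formula with integral remainder, \eqref{eqn.taylor} and \eqref{est.Y}
give
\[
\cJ(U_{q+1})-\cJ(U_q)=|V|_g^{1/2}Y+\cJ'(V)z
-\frac{g(Y_o,Y_o)}{4|V|_g^2}\cJ(V)+\mathcal E,\qquad
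[\mathcal E]\lec\de\vartheta+\de^{3/2}\lec\de\vartheta .
\]
By \eqref{eqn.cancel}, each of $Y$, $z-\bar z$ and $Y_o\otimes Y_o-\mathsf C$
is a sum over $I$ of profiles in $\cO(1;\mu_K)$ of zero average, evaluated at
$\la\Phi_{i(I)}$. By Lemma \ref{lem.param}(ii), they contribute
$O(\Ga^{-n_0})$ to the total entropy in the norm $[\cdot]$. Together with Lemma
\ref{lem.flow}(iv), this yields
\[
\big[\cS[U_{q+1}]-\cS[U_q]-\Delta\big]\lec\de\vartheta .
\]
By \eqref{def.d0}, $\cS[U_q]+\Delta-e-\de_{q+1}=\gamma-\tilde\gamma$. Lemma
\ref{lem.reg} and \eqref{ind.S} give $[\gamma-\tilde\gamma]\lec\de N^{-2}$,
which completes the proof.
\end{proof}

\section{Proofs of the inductive propositions}

\subsection{Proof of Proposition \ref{prop.ind}}

The tuple $(V_{q+1},w_{q+1},R_{q+1})$ of Sections \ref{sec.correction} and
\ref{sec.error} solves \eqref{eqn.ER}. Both $V_{q+1}$ and $U_{q+1}$ are
uniformly close to $V_q$, so they are future-directed and timelike. Since
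$\la\le\la_{q+1}$ and $\nu\le\nu_{q+1}/\Ga$, the norms of step $q+1$ are
bounded by those used above. Lemma \ref{lem.reg}, \eqref{est.Y} and
\eqref{rel.par} give
\[
[\pa V_{q+1}]_{L',q+1}\lec\nu\le\Ga^{-1}\nu_{q+1},\qquad
[w_{q+1}]_{L,q+1}\lec\de^{1/2}=\Ga^{-1}a_{q+1}.
\]
By \eqref{def.eps} and $b\le4/3$,
\[
\frac{\de\vartheta}{\de_{q+1}\Ga_{q+1}^{-1}}
=N^{2\alpha b-2/3}\,\Ga^{1+3b}\le\Ga^{-1}.
\]
So Propositions \ref{prop.R} and \ref{prop.S} give \eqref{ind.R} and
\eqref{ind.S} for $q+1$, again with a spare factor $\Ga^{-1}$. As
$\Ga\ge\Ga_0$, this factor absorbs all implicit constants when $\la_0$ is
large. Finally, \eqref{cauchy} follows from Lemma \ref{lem.reg},
\eqref{est.Y} and Lemma \ref{lem.flow}(i). \qed

\subsection{Proof of Proposition \ref{prop.bif}}

Let $i_0=\lfloor\nu/2\rfloor$. The sign $+$ corresponds to the construction
above. For the sign $-$ we replace $X_I,Z_I$ by $-X_I,-Z_I$ for all indices of
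color $i_0$. This affects none of the identities or estimates, and it leaves
$d_0$ and $z$ unchanged. Therefore
\[
U_{q+1}^+-U_{q+1}^-=2\,\ell\sum_{i(I)=i_0}X_I^\la+O(\de^{1/2}\vartheta).
\]
At the time $s=i_0$ there is an index $I=(0,j,c)$ of color $i_0$ with
$\chi_I^2\ge1/2$. The set where $\varrho_c(\mu_1\Phi_j)=1$ contains a ball of
radius $\gtrsim\mu_1^{-1}$. It therefore contains a full period cell of
$\la\Phi_{i_0}=\la x$, on which $M_I$ varies by $O(\mu_1/\la)$. Since
$\av{|W_{0,c}|^2}=\tr M_I\gtrsim1$, we have $|X_I^\la|\gtrsim\de^{1/2}$ at some
point of this cell. All other $X_{I'}^\la$ vanish at that point. This proves
\eqref{eqn.distance}, after increasing $M$ if necessary.

At time $t$ the smoothing operator uses the old tuple up to time $t+\nu^{-1}$.
The flow maps $\Phi_j$ use $V$ up to time $t+2\nu^{-1}$. The tensor $R_E$
depends only on the past, and all other operations are local in time. The sign
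enters only for $t\ge\frac12-3\nu^{-1}$. Since $4\nu^{-1}\le\nu_q^{-1}$, the
second assertion follows. \qed

\appendix
\section{Conservation of entropy above $1/3$}

The next lemma is the commutator argument of \cite{CET}, used as in
\cite{ED,GMS}. We include it to cover a general metric.

\begin{lem}\label{lem.rigid}
If $U\in C^\beta([0,1]\times\T^3)$ is a weak solution with $1/3<\beta<1$, then
$\div\cJ(U)=0$ in the sense of distributions, and $\cS[U]$ is constant.
\end{lem}

\begin{proof}
Let a subscript $\tau$ denote space-time mollification of the components at
scale $\tau$. The map $\cT$ is quadratic with smooth coefficients. Hence, on
compact subsets of $(0,1)\times\T^3$,
\[
C:=\cT(U_\tau)-\cT(U)_\tau=O(\tau^{2\beta}+\tau),\qquad
\pa U_\tau=O(\tau^{\beta-1}).
\]
Mollifying the equation gives
$(\div\cT(U_\tau))^\kappa=\pa_\iota C^{\iota\kappa}+o(1)$, where the last term
comes from the Christoffel symbols and tends to zero uniformly. Insert this in
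\eqref{eqn.entropy} for $U_\tau$, multiply by a test function and integrate by
parts. The result is $O(\tau^{3\beta-1}+\tau^\beta)+o(1)$. Letting $\tau\to0$
gives $\div\cJ(U)=0$. The continuous function $\cS[U]$ then has zero
distributional derivative.
\end{proof}

\end{document}
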